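# Isometric graphs of groups: almost convexity, automaticity, and Wise's non-Hopfian group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elder proved that an isometric multiple HNN extension of a group with the falsification by fellow traveler property is almost convex, and deduced that Wise's non-Hopfian CAT(0) group is almost convex. We extend his theorem to graphs of groups with quasiconvex edge groups. For abelian vertex groups and cyclic edge groups, we prove that the same hypotheses also make the group automatic. In particular Wise's group is automatic, so automatic groups need not be Hopfian. For tubular groups we prove the converse, which determines exactly which tubular groups are automatic.

## 1. Introduction

Generating sets are finite and symmetric. We write $|g|$ for word length and $B(r)$ for the closed ball about $1$ in the Cayley graph. Let $X$ generate $A$.

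- $(A,X)$ is *almost convex* [C] if there is $C$ such that any $g,g'$ with $|g|=|g'|=N$ and $d(g,g')\le2$ are joined in $B(N)$ by a path of length at most $C$.
- $(A,X)$ has the *falsification by fellow traveler property* (FFTP) [NS] if there is $k$ such that every non-geodesic edge path is synchronously $k$-fellow traveled by a shorter path with the same ends. Abelian groups and hyperbolic groups have FFTP for every generating set.
- A subgroup $U$ is *quasiconvex* if there is $Q$ such that all vertices of all geodesics between points of $U$ lie within $Q$ of $U$. It is *convex* if one can take $Q=0$.

### Previous results

Elder [E1] proved that a multiple HNN extension of an FFTP group is almost convex if it is *isometric*. This means that the associated subgroups are finitely generated and free, that every geodesic word for an element of one of them is a concatenation of its given generators ("totally geodesic"), and that corresponding generators have equal length. In [E2, Theorem 5.5] he removed freeness and obtained the basepoint loop shortening property. In [E3, Theorem 11.4] he replaced total geodesicity by a condition on distance patterns in the extension itself, and applied this to two examples:

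$$G_W=\langle a,b,s,t\mid [a,b],\ s^{-1}as=(ab)^2,\ t^{-1}bt=(ab)^2\rangle,$$
$$G_{1,1}=\langle a,b,s,t\mid [a,b],\ s^{-1}as=ab,\ t^{-1}at=ab^{-1}\rangle.$$

Wise [W] proved that $G_W$ is CAT(0) and non-Hopfian. He also claimed that it is automatic, but the proof was incorrect [E1, footnote 1]. Elder showed that it is *asynchronously* automatic. He recorded as open both its automaticity and the question whether all automatic groups are Hopfian [E3]. I know of no later resolution.

The combination theorems of [BGSS, HHRS] give asynchronous structures for many graphs of groups, and synchronous ones under additional hypotheses. Bridson and Reeves showed that Gersten's group $G_{1,1}$ is not automatic, as reported in [E2].

### New results

Consider a finite connected graph of groups with vertex set $V$. An oriented edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. The data are groups $A_v$, subgroups $U_e\le A_{o(e)}$, and isomorphisms $\phi_e=\phi_{\bar e}^{-1}:U_e\to U_{\bar e}$. Fix a maximal tree $\mathcal T$. The fundamental group $G$ is generated by the $A_v$ and letters $s_e$, subject to
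$$s_{\bar e}=s_e^{-1},\qquad us_e=s_e\phi_e(u)\quad(u\in U_e),\qquad s_e=1\quad(e\in\mathcal T).$$
Given generating sets $X_v$ of the $A_v$, put $S=\bigsqcup_v X_v\sqcup\{s_e:e\notin\mathcal T\}$.

**Theorem A.** *The pair $(G,S)$ is almost convex provided that:*

*(i) each $(A_v,X_v)$ has FFTP;*

*(ii) $|\phi_e(u)|_{X_{t(e)}}=|u|_{X_{o(e)}}$ for all $e$ and all $u\in U_e$;*

*(iii) each $U_e$ is quasiconvex in $(G,S)$.*

*Given (ii), condition (iii) holds if each $U_e$ is quasiconvex in its vertex group, and is convex there when $e\in\mathcal T$. In particular, every multiple HNN extension of an FFTP group along length-preserving isomorphisms of quasiconvex subgroups is almost convex.*

Elder's totally geodesic subgroups are quasiconvex and his isomorphisms preserve length, so Theorem A contains the theorem of [E1]. It also covers amalgams. Another new case is $\langle A,s\mid[s,U]=1\rangle$, for any hyperbolic $A$, any quasiconvex $U$ and any generating set of $A$.

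"Quasiconvex" cannot be weakened to "undistorted". Elvey Price [EP] showed that the extension of $F(a,b)\times\langle c\rangle$ by a letter $s$ centralizing $\langle ac,bc\rangle$ is not almost convex for the generators $a,b,c,s$.

Now suppose that the $A_v$ are finitely generated abelian and the edge groups are infinite cyclic. Write $U_e=\langle\alpha_e\rangle$ with $\phi_e(\alpha_e)=\alpha_{\bar e}$. Say that the graph of groups is in **convex position** if there are real numbers $m_e=m_{\bar e}>0$ such that each $m_e\alpha_e$ is a vertex of the polytope $\Pi_{o(e)}$, where
$$\Pi_v=\operatorname{conv}\{\pm m_f\alpha_f:o(f)=v\}\subset A_v\otimes\mathbb R .$$
Different edges may give the same vertex.

**Theorem B.** *Let the vertex groups be finitely generated abelian and the edge groups infinite cyclic.*

1. *Generating sets satisfying (i)–(iii) exist if and only if the graph of groups is in convex position.*
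2. *In that case $G$ is automatic.*

The group $G$ is *tubular* if all vertex groups are $\mathbb Z^2$ and all edge groups are $\mathbb Z$.

**Theorem C.** *A tubular group is automatic if and only if its graph of groups is in convex position. Hence every automatic tubular group is almost convex for some generating set.*

**Corollary D.**

1. *Wise's non-Hopfian group $G_W$ is automatic.*
2. *Every isometric multiple HNN extension of a finitely generated abelian group is automatic.*
3. *Every CAT(0) tubular group is automatic, and is almost convex for some generating set.*

*Proof.* (1) The vectors $\pm(1,0),\pm(2,2),\pm(0,1)$ are the vertices of a hexagon.

(2) The associated subgroups are trivial or infinite cyclic. Trivial ones contribute free factors $\mathbb Z$, and free products of automatic groups are automatic [Ep]. Apply Theorem B to the remaining factor.

(3) By the Flat Torus Theorem [BH, II.7.1], translation length defines a Euclidean norm on each $A_v\otimes\mathbb R$. Conjugate elements have equal translation length, so we may take $m_e=1/\|\alpha_e\|$. Points on a Euclidean sphere are vertices of their convex hull. ∎

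Theorem C recovers the result of Bridson and Reeves. For $G_{1,1}$ the two weights would have to agree, and $(1,0)$ is the midpoint of $(1,1)$ and $(1,-1)$. We make no claim about biautomaticity.

## 2. Almost convexity

### The tree of sheets

Let $Y$ be the following graph with vertex set $G\times V$. For $y=(g,v)$, put $y\cdot a=(ga,v)$ if $a\in A_v$, and $y\cdot e=(gs_e,t(e))$ if $o(e)=v$. Join $y$ to $y\cdot x$ for $x\in X_v$. Also join $y$ to $y\cdot e$ by an edge, called a *rung*. The group $G$ acts on the left, and
$$y\cdot u\cdot e=y\cdot e\cdot\phi_e(u)\qquad(u\in U_e).$$

A *sheet* is a copy $y\cdot A_v$ of the Cayley graph of $A_v$. The rungs from $y\cdot u$ to $y\cdot u\cdot e$, for $u\in U_e$, form a *strip*, whose *sides* are $y\cdot U_e$ and $y\cdot e\cdot U_{\bar e}$. Sheets and strips are the vertices and edges of the Bass–Serre tree [S]. So a path that leaves a sheet can first return to it only through the same strip.

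Give length $0$ to the rungs with $e\in\mathcal T$ and length $1$ to all other edges. Contracting the edges of length $0$ gives the Cayley graph $\Gamma$ of $(G,S)$. Paths in $\Gamma$ lift to paths of the same length, with any prescribed lifts of their ends. The distance $d$ between vertices of $Y$ is the word distance between their first coordinates.

**Lemma 2.1.** *Under (ii), sheets are isometrically embedded, and the sufficient condition for (iii) stated in Theorem A is valid.*

*Proof.* Suppose a path has both ends in a sheet $P$ and contains a rung. It then contains a subpath consisting of a rung, a path $\sigma$ in a sheet, and a rung back across the same strip. By (ii), this subpath can be replaced by one without rungs and of length at most $|\sigma|$. Induction on the number of rungs proves the first assertion.

If the original path is geodesic, then $\sigma$ is geodesic and the two rungs have length $0$. If the edge groups of $\mathcal T$ are convex, all vertices of $\sigma$ lie in a side of the strip. By (ii) we can push $\sigma$ across the strip without changing its vertices in $G$. Inductively, the original geodesic has the same vertices in $G$ as a geodesic of $P$. So quasiconvexity in the vertex groups implies (iii). ∎

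The next lemma adapts Elder's proof that FFTP implies almost convexity.

**Lemma 2.2.** *Let $(A,X)$ have FFTP with integer constant $k$. Let $p,q,x,y\in A$, real numbers $r,r'$ and an integer $D$ satisfy*
$$d(p,x)\le r,\qquad d(q,y)\le r',\qquad d(p,q)\le r+r',\qquad d(x,y)\le D.$$
*Then $x$ and $y$ are joined in $B(p,r)\cup B(q,r')$ by an edge path of length at most $(6k+1)D$.*

*Proof.* Concatenate geodesics $p\to x\to y\to q$ to get a path $\gamma$ of length $L\le r+r'+D$. At most $D$ applications of FFTP give a path $\gamma'$ from $p$ to $q$, of length at most $\min(L,r+r')$, that $\kappa$-fellow travels $\gamma$, where $\kappa=Dk$. The path $\gamma'$ lies in the union of the two balls.

Put $i=\max(0,d(p,x)-\kappa)$ and $j=\min(L,L-d(y,q)+\kappa)$. Either $\gamma(i)=\gamma'(i)=p$, or $d(p,\gamma(i))\le r-\kappa$. In both cases a geodesic from $\gamma(i)$ to $\gamma'(i)$ lies in $B(p,r)$. Likewise a geodesic from $\gamma'(j)$ to $\gamma(j)$ lies in $B(q,r')$. The route
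$$x\to\gamma(i)\to\gamma'(i)\to\gamma'(j)\to\gamma(j)\to y,$$
along $\gamma$, $\gamma'$ and these two geodesics, has length at most $D+6\kappa$. ∎

### Proof of Theorem A

Let the integers $k$ and $Q$ be common constants for (i) and (iii). Put $D=4Q+6$ and $C=(6k+2)D$.

**Claim.** *Let $z\neq1$ be a vertex or an edge midpoint of $\Gamma$. Let $\omega$ be an edge loop made of a geodesic from $1$ to $z$ and a geodesic back. Let $x_0,y_0$ be the vertices of $\omega$ immediately before and after $z$. Then $x_0$ and $y_0$ are joined in $B(|z|-\frac12)$ by an edge path of length at most $C$.*

Lift $\omega$ to a loop in $Y$. Among its non-geodesic subpaths with both ends in a common sheet, choose one, $\sigma$, with the fewest edges. The whole loop is a candidate, so $\sigma$ exists. Call its ends $p,q$ and their sheet $P$.

Both halves of $\omega$ are geodesic, so $\sigma$ has lengths $a,b\ge\frac12$ before and after $z$. Moreover
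$$|p|=|z|-a,\qquad |q|=|z|-b,\qquad d(p,q)\le a+b-1 .$$

Take an excursion of $\sigma$ out of $P$ and delete its first and last rungs. What remains has both ends in one side of a strip adjacent to $P$. It is geodesic by minimality, so by (iii) it stays within $Q$ of that side. Hence every vertex of $\sigma$ is within $Q+1$ of $P$.

From $x_0$, walk back along $\sigma$ for distance $Q+1$, stopping at $p$ if it comes sooner. Then take a shortest path to $P$, ending at $x$. This route has length at most $2Q+2$, and it stays within distance $d(p,x_0)\le a-\frac12$ of $p$. Construct $y\in P$ from $y_0$ and $q$ in the same way. Then $d(x,y)\le D$.

By Lemma 2.1 we may apply Lemma 2.2 in $P$, with $r=a-\frac12$ and $r'=b-\frac12$. Both $B(p,r)$ and $B(q,r')$ lie in $B(|z|-\frac12)$. Concatenating the three paths proves the claim.

Now let $|g|=|g'|=N$ and $d(g,g')\le2$. Some edge path of length at most $C$ joins $g$ to $g'$ and has all its vertices in $B(N)$. Indeed, either a geodesic does, or the claim applies to its middle vertex. An edge of this path leaves $B(N)$ only if both its ends have length $N$. Apply the claim to the midpoint of each such edge. The result is a path in $B(N)$ of length at most $C^2$. ∎

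## 3. Convex position

From now on the vertex groups are finitely generated abelian, written additively, and the edge groups are infinite cyclic. Put $\beta_e=\alpha_{\bar e}\in A_{t(e)}$.

Say that $f$ *follows* $e$ if $o(f)=t(e)$; we allow $f=\bar e$. Such a pair $(e,f)$ is *parallel* if $\beta_e$ and $\alpha_f$ are linearly dependent in $A_{t(e)}\otimes\mathbb R$, and *transverse* otherwise.

**Lemma 3.1.** *In convex position there are positive integers $m_e=m_{\bar e}$, homomorphisms $\xi_e:A_{t(e)}\to\mathbb Q$ with $\xi_e(\beta_e)=1$, and an integer $p\ge2$, such that*

- **(P)** *$m_f\alpha_f=\pm m_e\beta_e$ for parallel pairs;*
- **(T)** *$m_f|\xi_e(\alpha_f)|\le(1-1/p)\,m_e$ for transverse pairs.*

*Proof.* Start with real weights. Some linear functional $\xi_e$ attains its maximum on $\Pi_{t(e)}$ only at the vertex $m_e\beta_e$. Scale it so that $\xi_e(\beta_e)=1$. Then $m_f|\xi_e(\alpha_f)|<m_e$ for transverse pairs. Proportional vertices of a centrally symmetric polytope agree up to sign, so (P) holds in $A_{t(e)}\otimes\mathbb R$.

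The equations imposed on $(m,\xi)$ are linear with rational coefficients, and the other conditions are open. So there is a rational solution. Multiply all $m_e$ by an integer to clear denominators and to kill torsion in (P). Then take $p$ large. ∎

For $G_W$ one can take all $m_e=1$ and $p=3$. The functionals for $(1,0)$, $(0,1)$ and $(2,2)$ are $x-\frac23y$, $y-\frac23x$ and $\frac14(x+y)$.

### Proof of Theorem B(1)

Assume convex position, and fix generating sets $X_v^0$. Multiply all weights by a large integer so that $\eta_e=\xi_e/m_e$ has absolute value less than $1$ on $X^0_{t(e)}$. Put
$$X_v=X_v^0\cup\{j\alpha_f:o(f)=v,\ 0<|j|\le m_f\}.$$
By (P) and (T) there is $\delta\in(0,1)$ such that $|\eta_e|\le1-\delta$ on $X_{t(e)}\setminus\{\pm m_e\beta_e\}$ for all $e$. Also $\eta_e(m_e\beta_e)=1$. Therefore $|j\beta_e|=\lceil |j|/m_e\rceil$, which gives (ii). Condition (i) holds because the $A_v$ are abelian.

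For (iii), fix $e$. Put $y_0=(1,o(e))$ and $c=m_e\alpha_e\in G$. Orient the Bass–Serre tree away from the strip containing the rung from $y_0$ to $y_0\cdot e$. Regard its two adjacent sheets as entered through this strip, with types $e$ and $\bar e$. Define a real function $\pi$ on the vertices of $Y$ by three rules:

- $\pi(y_0\cdot j\alpha_e)=j/m_e$.
- $\pi$ has the same value at both ends of every rung.
- On a sheet entered with type $f$, we have $\pi(y\cdot x)=\pi(y)+\mu\,\eta_f(x)$, where the constant $\mu$ is determined by the values on the entry side.

On the first two sheets $\mu=1$. Leaving a sheet of entry type $f$ through a strip of type $f'$ multiplies $\mu$ by $\eta_f(m_{f'}\alpha_{f'})$. So either $|\mu|\le1-\delta$, or all pairs on the way were parallel and $\mu=\pm1$. In the latter case, (P) and induction show that $cy=y\cdot(\mu m_f\beta_f)$ throughout the sheet.

Thus $\pi$ changes by at most $1$ along each unit edge. It changes by at most $1-\delta$ unless the edge joins some $y$ to $c^{\pm1}y$. Edges of this exceptional kind do not change the distance to $y_0\cdot U_e$, because $c$ preserves that set. A geodesic from $y_0\cdot j\alpha_e$ to $y_0\cdot j'\alpha_e$ has length less than $|j-j'|/m_e+1$. So it has fewer than $1/\delta$ non-exceptional unit edges. This proves (iii).

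Conversely, assume (ii) and (iii). By Lemma 2.1, $U_e$ is quasiconvex in $A_v$, where $v=o(e)$. Give $A_v\otimes\mathbb R$ the norm with unit ball $\operatorname{conv}X_v$, so that $|x|\ge\|x\|$.

The rational point $\alpha_e/\|\alpha_e\|$ lies in the relative interior of a proper face. Let $x_1,\dots,x_k\in X_v$ represent the vertices of that face. There are positive integers $n,n_i$ with
$$n\alpha_e=\sum n_ix_i,\qquad \sum n_i=n\|\alpha_e\|.$$
The words $x_1^{jn_1}\cdots x_k^{jn_k}$ are therefore geodesic for all $j\ge1$. Quasiconvexity forces $k=1$, since otherwise $x_1$ is not proportional to $\alpha_e$. Also $|jn\alpha_e|=jn\|\alpha_e\|$, so (ii) gives $\|\alpha_e\|=\|\alpha_{\bar e}\|$. With $m_e=1/\|\alpha_e\|$, each $m_e\alpha_e$ is a vertex of the unit ball, and hence of $\Pi_v$. ∎

## 4. The automatic structure

We prove Theorem B(2) using the following characterization [Ep, Theorem 2.3.5]. A group is automatic if there are a finite alphabet mapping to it and a regular language mapping onto it, such that words with boundedly close values synchronously fellow travel with a uniform constant.

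Our paths are the usual coset normal forms, as in [BGSS, HHRS]. Neighboring paths stay close, but one may gain time on the other in each sheet. The new step is to insert bounded pauses that stop these gains from accumulating. The strict contraction (T) makes the pauses computable by a finite automaton.

### Blocks

Fix the data of Lemma 3.1 and a base vertex $y_0=(1,v_0)$. Orient the Bass–Serre tree away from the sheet of $y_0$. Every other sheet is entered through a strip of some type $e$. The side of that strip lying in the sheet is its *entry line*.

To treat the root sheet uniformly, give it a dummy entry type $*$ and entry line $\{y_0\}$. Set $t(*)=v_0$, $\beta_*=0$, $\xi_*=0$ and $m_*=1$. Declare all pairs $(*,f)$ transverse; they satisfy (T).

For each type $e$, choose $z_1,\dots,z_r\in\ker\xi_e$ that together with $\beta_e$ form a basis of $A_{t(e)}\otimes\mathbb Q$. Omit $\beta_e$ if $e=*$. Let $R_e\subset A_{t(e)}$ be the finite set of elements whose coordinates all lie in $[0,1)$. Each $x\in A_{t(e)}$ is uniquely
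$$x=k_e(x)\beta_e+n_1z_1+\dots+n_rz_r+\rho,\qquad k_e(x)=\lfloor\xi_e(x)\rfloor,\quad n_j\in\mathbb Z,\quad\rho\in R_e.$$
Using letters $z_j^{\pm1}$ and $[\rho]$, define the *block* of $x$ and its length by
$$B_e(x)=z_1^{n_1}\cdots z_r^{n_r}[\rho],\qquad\lambda_e(x)=1+\sum|n_j|.$$
Blocks correspond bijectively to elements of the transversal $T_e=\{x:k_e(x)=0\}$. We record three facts, in which $f$ follows $e$.

**(B1)** The exponents of $x+u$ differ from those of $x$ by an amount bounded in terms of $u$. So there is an integer $C\ge1$ such that $|\lambda_e(x+i\alpha_f)-\lambda_e(x)|\le C$ for all $e,f,x$ and $|i|\le m_f$. For parallel pairs the difference is $0$ for all $i$.

**(B2)** Let $u$ range over a fixed finite set, and let $M$ be sufficiently large. For $x\in T_e$, the numbers $k_e(x+u)$ and $\lambda_e(x+u)-\lambda_e(x)$ depend only on $u$, on $\rho$, and on the $n_j$ truncated to $[-M,M]$. Indeed $k_e(x+u)=k_e(\rho+u)$ and $n_j(x+u)=n_j(x)+n_j(\rho+u)$.

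**(B3)** Let $x\in T_e$ and let $J$ be a positive integer. If $|i|\le Jm_f$, then $|k_e(x+i\alpha_f)|\le Jm_e$. If the pair is transverse and $|i|\le Jpm_f$, then $|k_e(x+i\alpha_f)|\le J(p-1)m_e$. This follows from (P) and (T), because $0\le\xi_e(x)<1$ and both bounds are integers.

### A clock

A vertex $y$ in a sheet of entry type $e$ is uniquely $y=h\cdot x$, with $h$ on the entry line and $x\in T_e$. We shall define an integer departure time $\tau(h)$. The arrival time at $y$ is then
$$\ell(y)=\tau(h)+\lambda_e(x).$$
It follows that
$$\ell(y\cdot i\alpha_f)=\tau\big(h\cdot k_e(x+i\alpha_f)\beta_e\big)+\lambda_e(x+i\alpha_f).\tag{1}$$

Put $\tau(y_0)=0$. If the rung from $y$ to $y\cdot f$ leads away from the root, put
$$\tau(y\cdot f)=\begin{cases}1+\ell(y)&\text{if $(e,f)$ is parallel},\\[2pt] 1+\displaystyle\sup_{i\in\mathbb Z}\Big(\ell(y\cdot i\alpha_f)-K\big\lceil |i|/m_f\big\rceil\Big)&\text{if $(e,f)$ is transverse},\end{cases}\tag{2}$$
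where $K=Cp$. The supremum is McShane's formula for a Lipschitz envelope. Define the *pause* $\Delta(y,f)=\tau(y\cdot f)-\ell(y)-1$.

**Lemma 4.1.**

*(a) On an entry line of type $e$, we have $|\tau(h\cdot k\beta_e)-\tau(h)|\le K$ whenever $|k|\le m_e$.*

*(b) The supremum in (2) is attained at some $|i|\le pm_f$, and $0\le\Delta(y,f)\le Kp$.*

*Proof.* Statement (a) is trivial for the root. Assume it for a sheet of entry type $e$. We prove (b) for an outgoing strip of type $f$, and (a) for the next sheet.

If the pair is parallel, the pause is $0$ and the last term of (1) is independent of $i$. So (a) passes to the next sheet by (B3) with $J=1$.

If the pair is transverse, then (1), (a), (B1) and (B3) give
$$|\ell(y\cdot i\alpha_f)-\ell(y)|\le K(p-1)+Cp=Kp\qquad(|i|\le pm_f).\tag{3}$$
This holds for every $y$ on the near side of the strip.

Suppose $|i|>pm_f$, and move $i$ toward $0$ by $pm_f$. This lowers the penalty $K\lceil|i|/m_f\rceil$ by exactly $Kp$. By (3) it lowers $\ell(y\cdot i\alpha_f)$ by at most $Kp$. So the supremum may be restricted to $|i|\le pm_f$. Taking $i=0$ gives $\Delta\ge0$, and (3) gives $\Delta\le Kp$.

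Finally,
$$\tau(y\cdot f\cdot j\beta_f)=1+\sup_i\Big(\ell(y\cdot i\alpha_f)-K\big\lceil|i-j|/m_f\big\rceil\Big).$$
Changing $j$ by at most $m_f$ changes each term by at most $K$. This is (a) for the next sheet. ∎

### The language

Add a letter $e$ for each oriented edge, evaluating to $s_e$, and a letter $\square$ evaluating to $1$. In the root sheet put $W(y_0\cdot x)=B_*(x)$. For an outgoing rung from $y$ to $y\cdot f$, and $x\in T_f$, put
$$W(y\cdot f\cdot x)=W(y)\,f\,\square^{\Delta(y,f)}\,B_f(x).$$
The word $W(y)$ has length $\ell(y)$ and evaluates to the first coordinate of $y$. It describes a path with bounded steps from $y_0$ to $y$. A block that starts at $h$ starts at time $\tau(h)$.

**Lemma 4.2.** *The language $\mathcal L=\{W(y):y\in G\times V\}$ is regular.*

*Proof.* Put $e_0=*$. The language consists of the words
$$B_{e_0}(x_0)\,e_1\square^{d_1}B_{e_1}(x_1)\cdots e_n\square^{d_n}B_{e_n}(x_n),\qquad x_i\in T_{e_i},$$
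in which $e_{i+1}$ follows $e_i$, we have $x_i\ne0$ whenever $e_{i+1}=\bar e_i$, and each $d_i$ is the correct pause. Only the last condition needs discussion.

Define the *profile* of a point $h$ on an entry line of type $e$ to be
$$\Theta(h)=\big(\tau(h\cdot k\beta_e)-\tau(h)\big)_{|k|\le p^2m_e}.$$
By Lemma 4.1(a) there are only finitely many profiles. Let $y=h\cdot x$ with $x\in T_e$, and let the rung to $y\cdot f$ be outgoing. By (2) and Lemma 4.1(b), both $\Delta(y,f)$ and $\Theta(y\cdot f)$ are determined by the differences $\ell(y\cdot i\alpha_f)-\ell(y)$ in the following ranges.

- For a parallel pair, $|i|\le p^2m_f$. Here (B3) gives $|k_e(x+i\alpha_f)|\le p^2m_e$.
- For a transverse pair, $|i|\le(p^2+p)m_f$. Here (B3) with $J=p+1$ gives $|k_e(x+i\alpha_f)|\le(p^2-1)m_e$.

In both cases (1) uses only values of $\tau$ within the window recorded by $\Theta(h)$. By (B2), therefore, $\Delta(y,f)$ and $\Theta(y\cdot f)$ are functions of $e$, $f$, $\Theta(h)$, the letter $[\rho]$ and the truncated exponents of $B_e(x)$.

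These data range over a finite set. An automaton starts with type $*$ and the zero profile, and records the data as it reads a block. On reading $f$ it computes the pause and the new profile. It then checks that the correct bounded number of letters $\square$ follows. ∎

**Lemma 4.3.** *If $y,y'$ are adjacent in $Y$, then $W(y)$ and $W(y')$ synchronously fellow travel with a uniform constant.*

*Proof.* If $y,y'$ are joined by a rung, one word is the other followed by at most $Kp+2$ letters.

Otherwise $y'=y\cdot u$ with $u\in X_v$. The two paths pass through the same sheets, of entry types $e_0,\dots,e_n$. Let their $i$th blocks start at $h_i$ and $h_i'$, and let the $i$th block of $W(y)$ be $B_{e_i}(x_i)$ with $x_i\in T_{e_i}$. Working backward from $u_n=u$, define
$$k_i=k_{e_i}(x_i+u_i),\qquad u_{i-1}=k_i\alpha_{e_i}.$$
Then $h_i'=h_i\cdot k_i\beta_{e_i}$, and the $i$th block of $W(y')$ is $B_{e_i}(x_i+u_i)$.

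There is a uniform integer $J$ with $|k_n|\le Jm_{e_n}$. By (B3), $|k_i|\le Jm_{e_i}$ for all $i$. So the $u_i$ lie in a fixed finite set. Corresponding blocks therefore start boundedly close together, and by (B1) their exponents differ boundedly.

The position at a given time along $z_1^{n_1}\cdots z_r^{n_r}$ is a uniformly Lipschitz function of the exponents. So corresponding blocks have boundedly different lengths, and they uniformly fellow travel when started simultaneously. Their actual starting times satisfy
$$|\tau(h_i)-\tau(h_i')|\le JK$$
by Lemma 4.1(a), independently of $i$ and $n$. At most $Kp+1$ letters separate consecutive blocks. Since all steps have bounded size, the whole paths uniformly fellow travel. ∎

Vertices of $Y$ at distance at most $D$ are joined by a path with at most $|V|(D+1)$ edges. So Lemmas 4.2 and 4.3 show that $\mathcal L$ is an automatic structure for $G$. This completes the proof of Theorem B. ∎

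## 5. The converse for tubular groups

Let $G$ be tubular and automatic, and let $X_v$ be the standard generators of $A_v=\mathbb Z^2$. We construct weights in convex position by differentiating rescaled limits of the automatic structure.

We use standard facts from [Ep, §§2.3–2.5]. The group $G$ satisfies a quadratic isoperimetric inequality. It has an automatic structure over $S$ with a unique word $w_g$ for each $g$. In this section put $\ell(g)=|w_g|$. There is $K\ge1$ such that, for all $g,g'$ and $t$,
$$|\ell(g)-\ell(g')|\le Kd(g,g'),\qquad d(w_g(t),w_{g'}(t))\le Kd(g,g').\tag{4}$$
A prefix of an accepted word extends to an accepted word by boundedly many letters. So, after enlarging $K$, if $h=w_g(t)$ for an integer $t\le\ell(g)$, then
$$|\ell(h)-t|\le K,\qquad d(w_h(n),w_g(n))\le K\quad(n\le t).\tag{5}$$

**Lemma 5.1.** *Each $A_v$ is undistorted in $G$.*

*Proof.* The graph $Y$ is the 1-skeleton of the universal cover of the usual complex of tori and annuli. This cover is a contractible 2-complex, so each loop bounds a unique 2-chain. For a loop with $n$ edges, that chain has $\ell^1$-norm $O(n^2)$.

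Let $P$ be the plane through $(1,v)$ and let $0\ne x\in A_v$. Let $\gamma$ be any path with $n$ edges from $(1,v)$ to $(x,v)$. Choose a standard basis vector $b$ with $|\det(x,b)|=\|x\|_\infty$, and put $g=nb\in A_v$. The paths $\gamma$ and $g\gamma$, together with two segments in direction $b$, form a loop with $4n$ edges.

Let $\gamma_0$ be a path in $P$ with the same ends as $\gamma$, and let $c$ be the chain bounded by $\gamma-\gamma_0$. Our loop bounds $c-gc+c_0$, where $c_0$ is supported in $P$ and has signed area $\pm n\|x\|_\infty$. Since $g$ translates $P$, the coefficients of $c-gc$ on the squares of $P$ sum to zero. Hence $n\|x\|_\infty=O(n^2)$, that is, $\|x\|_\infty=O(n)$. ∎

**Lemma 5.2.** *For each $\delta\in(0,1)$ there is $\varepsilon>0$ such that the following holds for all large integers $R$. If $\ell(g)\ge R$ and $P=gA_v$, there are $g',g''\in P$ and an integer $t\ge\ell(g)-R$ such that, with $q=\ell(g')-t$,*
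$$d(g,g')\le R,\qquad \varepsilon R\le q\le2R,\qquad d(w_{g'}(t),g'')\le\delta q.$$

*Proof.* Put $t_1=\ell(g)-R$. If $d(w_g(t_1),P)\le\delta R$, take $g'=g$, $t=t_1$, and $g''$ a nearest point of $P$.

Otherwise view $P$ as a sheet. The ball of radius $\delta R$ about $w_g(t_1)$ lies in one component of $Y\setminus P$. That component is attached to $P$ along one side $L$ of one strip.

Move from $g$ away from $L$ by $\lfloor\delta R/K\rfloor$ steps in a basis direction transverse to $L$, reaching $g'\in P$. By Lemma 5.1, $d(g',L)\ge\varepsilon R$ for some $\varepsilon\in(0,1)$ depending only on $\delta$. By (4), $w_{g'}(t_1)$ lies in the ball. So $w_{g'}$ meets $L$ at some point $g''$ at a time $t\in[t_1,\ell(g')]$. Then $\varepsilon R\le\ell(g')-t\le R+\delta R$. ∎

### Rescaled limits

Write $E_v=A_v\otimes\mathbb R$ and $E=\bigoplus_vE_v$, with Euclidean norms $|\cdot|$. Real Lipschitz functions extend from subsets of metric spaces. So Lemma 5.1 gives a Lipschitz map $\chi:G\to E$ whose $v$-component is the identity on $A_v$. By (4), the maps
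$$\Phi_n:G\to E\times\mathbb R,\qquad\Phi_n(g)=\big(\chi(w_g(n)),\ \ell(g)\big)$$
are Lipschitz uniformly in $n$.

A *$v$-limit* is a map $\Phi=(\psi,\theta):E_v\to E\times\mathbb R$ of the form
$$\Phi(x)=\lim\tfrac1n\Phi_n\big(g_n\lfloor nx\rfloor\big).$$
Here $n\to\infty$ along a subsequence, $d(1,g_n)=O(n)$, and $\lfloor nx\rfloor\in A_v$ is taken coordinatewise. By Arzelà–Ascoli, every such sequence $(g_n)$ has a subsequence defining a limit. All limits have a common Lipschitz constant, so they are differentiable almost everywhere by Rademacher's theorem.

Let $\mathcal D_v$ be the closure of the set of derivatives of $v$-limits at points where $\theta>1$. It is a compact set of linear maps $D=(D',D''):E_v\to E\times\mathbb R$. For any norm $\nu$ on $E\times\mathbb R$ and any $a\in E_v$,
$$\max_{D\in\mathcal D_v}\nu(Da)=\sup\frac{\nu(\Phi(x+ra)-\Phi(x))}{r}.\tag{6}$$
The supremum is over all $v$-limits and all segments $[x,x+ra]\subset\{\theta>1\}$ with $r>0$. To bound a difference quotient by the left side, integrate along almost every nearby parallel segment and use continuity. The other inequality is immediate.

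**Lemma 5.3.**

*(a) Some $D\in\mathcal D_v$ has $D'\ne0$. For each $a\ne0$ in $E_v$, some $D\in\mathcal D_v$ has $Da\ne0$.*

*(b) For every edge $e$ and norm $\nu$, we have $\max_{\mathcal D_{o(e)}}\nu(D\alpha_e)=\max_{\mathcal D_{t(e)}}\nu(D\beta_e)$.*

*(c) The image of every $D\in\mathcal D_v$ contains $(0,1)$.*

*Proof.* (a) Take a limit with $g_n=1$. Then $\theta(0)=0$, and $\theta(x)\to\infty$ as $x\to\infty$ by Lemma 5.1. So $\mathcal D_v$ is nonempty, and (6) gives the second assertion.

We have $d(w_g(n),g)\le\max(0,\ell(g)-n)$. So the $v$-component of $\psi(x)$ equals $x$ wherever $\theta(x)\le1$. Let $\Omega$ be the unbounded component of $\{\theta>1\}$. Its boundary lies in $\{\theta=1\}$ and meets every ray from $0$. Hence $\psi$ is nonconstant on $\partial\Omega$, and so on $\Omega$. Its derivative therefore cannot vanish almost everywhere on $\Omega$.

(b) Let $(g_n)$ define an $o(e)$-limit $\Phi$, and fix $x$. A subsequence of $(g_n\lfloor nx\rfloor s_e)$ defines a $t(e)$-limit $\tilde\Phi$. The relation $\alpha_es_e=s_e\beta_e$ gives $\tilde\Phi(r\beta_e)=\Phi(x+r\alpha_e)$ for all real $r$. By (6), the left side of (b) is at most the right side. Now exchange $e$ and $\bar e$.

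(c) Below, $C$ denotes constants independent of $\Phi$, $x$, $\delta$ and $r$. Let $D$ be the derivative of $\Phi$ at a point $x$ with $\theta(x)>1$. By compactness it suffices to find, for each $\delta\in(0,1)$, a vector $u$ with $|u|\le C$ and $|Du-(0,1)|\le C\delta$.

Fix $0<r<\theta(x)-1$. Apply Lemma 5.2 with $g=g_n\lfloor nx\rfloor$ and $R=\lfloor rn\rfloor$. For large $n$ we have $t\ge\ell(g)-R\ge n$. So (5) gives
$$\Phi_n(g')-\Phi_n(w_{g'}(t))=(0,q)+O(1).$$
It follows that $|\Phi_n(g')-\Phi_n(g'')-(0,q)|\le C\delta q+O(1)$. Also $d(g',g'')\le2q$.

Divide by $n$ and pass to a subsequence, using Lemma 5.1. We obtain points $x',x''$ within $Cr$ of $x$, and a number $\sigma\in[\varepsilon r,2r]$, with
$$|x'-x''|\le C\sigma,\qquad|\Phi(x')-\Phi(x'')-(0,\sigma)|\le C\delta\sigma .$$
By differentiability, $\Phi(x')-\Phi(x'')=D(x'-x'')+o(r)$ as $r\to0$. Any limit point $u$ of $(x'-x'')/\sigma$ is as required. ∎

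### Proof of Theorem C

Sufficiency is Theorem B, and the last sentence of Theorem C follows from Theorems A and B once necessity is proved.

For $\Lambda>0$, let $\nu(y,r)=(\Lambda^2|y|^2+r^2)^{1/2}$ on $E\times\mathbb R$, and put
$$\|a\|=\max_{D\in\mathcal D_v}\nu(Da)\qquad(a\in E_v).$$
By Lemma 5.3(a) this is a norm. Call $e$ *active* if $D'\alpha_e\ne0$ for some $D\in\mathcal D_{o(e)}$. Choose $\Lambda$ so large that
$$\|\alpha_e\|>\max_{D\in\mathcal D_{o(e)}}|D''\alpha_e|\qquad\text{for every active }e.\tag{7}$$
Put $m_e=1/\|\alpha_e\|$. By Lemma 5.3(b), $m_e=m_{\bar e}$.

Suppose that $a=m_e\alpha_e$ is not a vertex of $\Pi_v$, where $v=o(e)$. The set $\Pi_v$ lies in the unit ball of the plane $E_v$, and $\|a\|=1$. So $a$ is interior to a segment joining two vertices $a_1,a_2$ of $\Pi_v$. These are distinct unit vectors. They are not antipodal, since $\|a\|=1$, so they form a basis of $E_v$.

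Choose $D\in\mathcal D_v$ with $\nu(Da)=1$. Since $\nu(Da_i)\le1$ and $\nu$ is strictly convex, $Da_1=Da_2=Da$. Thus $D$ has rank one. By Lemma 5.3(c) its image is $0\times\mathbb R$, so $|D''a_i|=1=\|a_i\|$ for $i=1,2$.

By (7), neither $a_1$ nor $a_2$ comes from an active edge. So the first component of every element of $\mathcal D_v$ vanishes on the basis $a_1,a_2$. This contradicts Lemma 5.3(a). Hence the graph of groups is in convex position. ∎
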